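\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\uHom}{\underline{Hom}}
\DeclareMathOperator{\uExt}{\underline{Ext}}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\wts}{\mathbb{X}}
\newcommand{\dm}{\mathrm{dom}}
\newcommand{\gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\spr}{\widetilde{\mathcal{N}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\gr}{\mathcal{G}r}
\newcommand{\str}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
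\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\tB}{\widetilde{\mathscr{B}}}
\newcommand{\tQ}{\widetilde{\mathscr{Q}}}
\newcommand{\tstd}{\widetilde{\Delta}}
\newcommand{\tcos}{\widetilde{\nabla}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\tD}{\widetilde{\mathrm{D}}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Pf}{\mathsf{P}}
\newcommand{\Kr}{\mathsf{K}}
\newcommand{\Se}{\mathsf{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\coh}{\mathrm{Coh}^{G\times\gm}}
\newcommand{\excoh}{\mathrm{ExCoh}^{G\times\gm}}
\newcommand{\der}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\Kb}{\mathrm{K}^{\mathrm{b}}}
\newcommand{\dmix}{\mathrm{D}^{\mathrm{mix}}}
\newcommand{\tilt}{\mathrm{Tilt}}
\newcommand{\parity}{\mathrm{Parity}}
\newcommand{\Waff}{W_{\mathrm{aff}}}
\newcommand{\rs}{\mathrm{rs}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
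\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Exotic sheaves on partial resolutions]{Exotic sheaves on partial resolutions of the nilpotent cone in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the exotic t-structure on partial resolutions of the nilpotent cone for every reductive group in every characteristic, and identify its tilting objects with parahoric-constructible parity sheaves on the dual affine Grassmannian. This proves a conjecture of Chan, Rider and Sobaje. It also extends the modular Arkhipov--Bezrukavnikov--Ginzburg equivalence, and cohomology vanishing on $T^*(G/B)$, to bad primes.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $\Bbbk$, and let $B\subset P$ be a Borel and a parabolic subgroup. We impose no condition on $G$ or on the characteristic of $\Bbbk$. Let $\spr=T^*(G/B)$, and let
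\[\spr^P=G\times^P\Spec\Bbbk[P\times^B(\fg/\mathfrak b)^*]\]
be its affinization relative to $G/P$. This normal variety receives a projective birational map $\mu_P:\spr\to\spr^P$. Our subject is the category $\der\coh(\spr^P)$.

Chan, Rider and Sobaje \cite{CRS} studied this category when the derived subgroup of $G$ is simply connected and $\fg$ has a nondegenerate invariant bilinear form. They work with $G\times^P(\mathcal N\cap\mathfrak p)$, where $\mathcal N\subset\fg$ is the nilpotent cone. This variety is $\spr^P$ by \cite[Lemma 3.2(2)]{CRS}, a lemma which rests on the normality of nilpotent cones in good characteristic. At small primes the affinization is the natural substitute. For $\mathrm{SL}_2$ in characteristic $2$, for example, the moment map sends $\spr$ inseparably onto a plane, while $\spr^G$ is still the quadric cone.

\subsection{Extreme cases}
For $P=B$, Bezrukavnikov \cite{B2} introduced the \emph{exotic} t-structure. Mautner and Riche \cite{MR1} showed that in any characteristic its heart $\excoh(\spr)$ is a graded highest weight category, with simple objects $\sL(\lambda)\la n\ra$ labelled by weights $\lambda$ and integers $n$.

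For $P=G$ and good characteristic, one has the perverse coherent t-structure on the nilpotent cone \cite{B1}. Its heart is graded properly stratified \cite{M}, and the derived category of the heart is the original category \cite{Ac}.

\subsection{Partial resolution}
Under the hypotheses above, the main theorems of \cite{CRS} give an exotic t-structure on $\der\coh(\spr^P)$ with a graded properly stratified heart. We remove the hypotheses and determine the heart.

\begin{thm}\label{thm:A}
There is a unique t-structure on $\der\coh(\spr^P)$ for which $\mu_{P*}$ is t-exact. Its heart $\excoh(\spr^P)$ is the Serre quotient of $\excoh(\spr)$ by the objects $\sL(\lambda)\la n\ra$ with $\lambda$ not antidominant for the Levi factor of $P$. Moreover, $\mu_{P*}$ is a Verdier quotient functor, and
\[\der\excoh(\spr^P)\cong\der\coh(\spr^P).\]
\end{thm}

\begin{thm}\label{thm:B}
The category $\excoh(\spr^P)$ is graded properly stratified. Its tilting objects coincide with its cotilting objects, and they are vector bundles.
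\end{thm}

\subsection{Relation with constructible sheaves}
Let $\gr$ be the affine Grassmannian of the complex dual group $G^\vee$. Let $\sI\subset\sP$ be the Iwahori and parahoric subgroups attached to $B\subset P$. We write $\parity_{(\sP)}(\gr,\Bbbk)$ for the category of parity complexes \cite{JMW} constructible along $\sP$-orbits, and $\dmix_{(\sP)}(\gr,\Bbbk)=\Kb\parity_{(\sP)}(\gr,\Bbbk)$ for the mixed derived category of \cite{AR}. The first two equivalences below were predicted in \cite[\S1.3]{CRS}.

\begin{thm}\label{thm:C}
For all $G$, $P$ and $\Bbbk$ there are equivalences
\begin{align*}
\parity_{(\sP)}(\gr,\Bbbk)&\cong\tilt(\spr^P),\\
\dmix_{(\sP)}(\gr,\Bbbk)&\cong\der_{\mathrm{perf}}\coh(\spr^P),\\
\dmix_{(\sI)}(\gr,\Bbbk)\big/\dmix_{(\sP)}(\gr,\Bbbk)^\perp&\cong\der\coh(\spr^P).
\end{align*}
They take the shift $[1]$ of parity complexes to the twist $\la-1\ra$.
\end{thm}

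The cases $P=B$ and $P=G$ were known in characteristic $0$ \cite{ABG,Gi}, and in good characteristic under mild conditions on $G$ \cite{ARd1,ARd2,MR2}. To our knowledge even these two cases are new at bad primes, where spherical parity sheaves need not be perverse \cite{JMW2}.

\subsection{Relation with algebraic geometry}
We need to know that $\mu_P$ is a rational resolution. The proof gives more.

\begin{thm}\label{thm:D}
In every characteristic, $H^j(T^*(G/B),\str(\lambda))=0$ for all $j>0$ and all dominant weights $\lambda$.
\end{thm}

This is due to Broer \cite{Br} in characteristic $0$, and to Kumar, Lauritzen and Thomsen \cite{KLT} in good characteristic.

\subsection{Methods and other work}
We use no information about nilpotent orbits. Everything is deduced from reflection functors on the Grothendieck resolution, which come from \cite{BM,BR}. The new ingredients are a splitting (Lemma \ref{lem:split}) and a characteristic-free proof that Bott--Samelson objects are vector bundles (Proposition \ref{prop:vb}). The latter fact is in \cite{BM} for characteristic zero or larger than the Coxeter number.

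For Theorem \ref{thm:C} we follow the plan of Dodd \cite{Do} and Mautner--Riche \cite{MR2}, and compare both sides with Soergel-type modules. Their use of the regular centralizer requires good characteristic. We replace it by a decomposition at the generic point, as in Abe's version of Soergel bimodules \cite{Ab}. Localization to the torus is also the method of Dhillon and Taylor \cite{DT}, who treat a different, Iwahori--Whittaker, equivalence. Unmixed parahoric equivalences in characteristic $0$ are proved in \cite{CD}. The exotic t-structure on the smooth variety $T^*(G/P)$ is the subject of \cite{ACR}.

\subsection{Contents}
Section \ref{sec:back} fixes notation and states the results we quote. Section \ref{sec:vb} proves Theorem \ref{thm:D}. The t-structure is constructed in Section \ref{sec:partial}, and its heart is studied in Section \ref{sec:heart}. Section \ref{sec:parity} proves Theorem \ref{thm:C}.

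\section{Background}\label{sec:back}

\subsection{Notation}
Fix a maximal torus $T\subset B$ with character lattice $\wts$. Let $\Phi$ be the root system, $\Sigma$ the set of simple roots, and $W$ the Weyl group. The roots of $B$ are negative. Let $U$ be the unipotent radical of $B$, and $\fu$ its Lie algebra. The group $\gm$ acts on $\fg^*$ by $z^{-2}$, so linear functions have degree $2$. The functor $\la1\ra$ raises degrees by one, and we call $\cF\la n\ra$ a \emph{twist} of $\cF$. All sheaf functors are derived. We put
\[\uHom^j(\cF,\cG)=\bigoplus_n\Hom(\cF\la n\ra,\cG[j]),\]
with the $n$th summand in degree $n$, and $\uHom=\uHom^0$.

The varieties $\spr^P$ depend only on the adjoint group. The scheme-theoretic centre $Z$ of $G$ acts trivially on them, so equivariant sheaves split into blocks indexed by the characters $\wts/\mathbb Z\Phi$ of $Z$. Let $G'$ be the simply connected cover of the derived subgroup. Since $G$ is the quotient of $G'\times Z$ by the centre of $G'$, restriction identifies each block for $G$ with a block for $G'$. Likewise, each component of $\gr$ is identified with the corresponding component for $G'$, compatibly with parahoric orbits. All our statements can therefore be transported from $G'$ block by block.

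\emph{From now on $G$ is semisimple and simply connected.} In particular, every coroot is nonzero as an element of $\ft=\mathrm{Lie}(T)$.

\subsection{Parabolic data}\label{ss:parabolic}
For $I\subset\Sigma$, let $P_I\supset B$ be the associated parabolic subgroup and $\fu_I$ the Lie algebra of its unipotent radical. Let $W_I$ be its Weyl group, with longest element $w_I$ of length $n_I$. Let $\wts_I^+$ be the set of weights dominant for $I$. Put
\[\tg_I=G\times^{P_I}(\fg/\fu_I)^*,\qquad \tg=\tg_\varnothing .\]
These are smooth varieties of dimension $\dim G$. The natural map $\pi_I:\tg\to\tg_I$ is projective and surjective. It embeds $\tg$ in $\tg_I\times_{G/P_I}G/B$ as the zero scheme of a regular section of the bundle associated with $(\fu/\fu_I)^*$. The adjunction formula gives $\pi_I^!\cong\pi_I^*\la-2n_I\ra$, so the functor
\[\Xi_I=\pi_I^*\pi_{I*}\la-n_I\ra\]
is self-adjoint. When $I=\{\alpha\}$ we use the subscript $s=s_\alpha$.

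The zero fibre of the smooth map $\tg\to\ft^*$ is $i:\spr\hookrightarrow\tg$. We write $\spr^I=\spr^{P_I}$ and $\mu=\mu_{P_I}$. The Stein factorization of $\pi_Ii$ is
\[\spr\xrightarrow{\ \mu\ }\spr^I\xrightarrow{\ q_I\ }\tg_I ,\]
with $q_I$ finite. Let $\tD$, $\D$ and $\D^I$ be the bounded derived categories of $G\times\gm$-equivariant coherent sheaves on $\tg$, $\spr$ and $\spr^I$. The category $\tD$ is generated by the twists of the line bundles $\str(\lambda)$. It is linear over the graded ring $R=\Bbbk[\ft^*]$.

Let $\ft^*_\rs$ be the open set where no coroot vanishes, and $\tg_\rs$ its preimage in $\tg$. Extend $h\in\ft^*_\rs$ by zero on the root spaces. For $\beta>0$, the functional $u_{-\beta}(c)\cdot h$ takes the value $\pm c\,h(\beta^\vee)$ on the root vector $e_\beta$. Induction on the height of $\beta$ now gives two facts. First, $u\mapsto u\cdot h$ is an isomorphism from $U$ onto the fibre of $(\fg/\fu)^*\to\ft^*$ over $h$. Second, the fibre of $\pi_I$ through $(h,B)$ consists of the reduced points $(h,wB)$, $w\in W_I$. Hence $\tg_\rs\cong G/T\times\ft^*_\rs$, and $\pi_I$ restricts to a $W_I$-torsor from $\tg_\rs$ onto an open subset of $\tg_I$, with preimage $\tg_\rs$.

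\begin{lemma}\label{lem:nak}
Let $\cF,\cG\in\tD$ and $m\in\mathbb Z$.
\begin{enumerate}
\item We have $\uHom^j(\cF,\cG)=0$ for all $j>m$ if and only if $\uHom^j(i^*\cF,i^*\cG)=0$ for all $j>m$. In that case $\Bbbk\otimes_R\uHom^m(\cF,\cG)\cong\uHom^m(i^*\cF,i^*\cG)$.
\item If $\uHom^j(i^*\cF,i^*\cG)=0$ for all $j\ne0$, then $\uHom(\cF,\cG)$ is free over $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The subvariety $\spr$ is cut out by a basis of $\ft$, which is a regular sequence. So $R\uHom(i^*\cF,i^*\cG)\cong\Bbbk\otimes^L_RR\uHom(\cF,\cG)$. The grading of each $\uHom^j(\cF,\cG)$ is bounded below, as one sees on line bundles. Divide by one basis vector at a time, and apply the graded Nakayama lemma to the long exact sequences.
\end{proof}

\subsection{Orders on $\wts$}
Let $\Waff=W\ltimes\wts$, with the length function of \cite[\S2.2]{MR1}. Its finite subgroup of elements of length zero is denoted by $\Omega$. A simple reflection is \emph{finite} if it lies in $W$. The group $\Waff$ acts on the right on $\wts=W\backslash\Waff$, by $\lambda\cdot(vt_\nu)=v^{-1}\lambda+\nu$.

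Let $w_\lambda$ be the shortest element of $Wt_\lambda$, and write $\nu\le\lambda$ if $w_\nu\le w_\lambda$ in the Bruhat order. For $\alpha\in\Sigma$ we have $s_\alpha\nu<\nu$ exactly when $\la\nu,\alpha^\vee\ra>0$. The largest element of $W_I\nu$ is its $I$-dominant element $\dm_I(\nu)$, and the map $\dm_I$ preserves the order. For $\lambda\in\wts_I^+$, the smallest element of $W_I\lambda$ is $\lambda^-=w_I\lambda\in-\wts_I^+$.

We call a finite $W_I$-stable lower set $\Gamma\subset\wts$ \emph{saturated}. An example is $\{\nu\mid\nu\le\lambda\}$ for $\lambda\in\wts^+_I$. Every finite set lies in a saturated one.

\subsection{The braid group action}
The braid group of $\Waff$ has the standard elements $T_w$ and the Bernstein elements $\theta_\lambda$, with $\theta_\lambda=T_{t_\lambda}$ for dominant $\lambda$. By \cite{Ri1,BR} it acts on $\tD$ and on $\D$, compatibly with $i^*$. We use the right action $b\mapsto J_b$ of \cite[\S3]{MR1}, so that $J_{bb'}\cong J_{b'}J_b$, and we write $J_w=J_{T_w}$. We need the following properties. In the first three, $s=s_\alpha$ is finite.
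\begin{enumerate}
\item[(B1)] $J_{\theta_\lambda}$ is the tensor product with $\str(\lambda)$. On $\tg$, the functor $J_s$ has kernel $\str_{Z_s}\la-1\ra$, where $Z_s$ is the non-diagonal component of $\tg\times_{\tg_s}\tg$. We have $J_s\str\cong\str\la-1\ra$.
\item[(B2)] The two components give functorial distinguished triangles in $\tD$,
\[\cF\la1\ra\to\Xi_s\cF\to J_s\cF\to\qquad\text{and}\qquad J_s^{-1}\cF\to\Xi_s\cF\to\cF\la-1\ra\to ,\]
where the last map displayed is the counit.
\item[(B3)] On $\spr$, the functor $J_s$ has kernel $\str_{Z'_s}\la-1\ra$, and there is an exact sequence
\[0\to\str_{Y_s}(-\rho,\rho-\alpha)\to\str_{Z_s'}\to\str_\Delta\to0.\]
Here $Y_s$ is the fibre square of $G\times^B(\fg/\mathfrak p_s)^*$ over $T^*(G/P_s)$.
\item[(B4)] For each non-finite simple reflection $s$ there are a finite simple reflection $t$ and a braid $b$ with $T_s=bT_tb^{-1}$ \cite[Lemma 6.1.2]{Ri2}.
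\end{enumerate}
In (B4) we fix $b$ and $t$, and put $\Xi_s=J_b^{-1}\Xi_tJ_b$. Then for every simple reflection $s$ the functor $\Xi_s$ is self-adjoint, and the triangles of (B2) exist.

\begin{remark}
One version of \cite{BR} excludes type $F_4$ in characteristic $2$ and type $G_2$ in characteristic $3$, whereas \cite{MR1} uses the action in all characteristics. The only relations that are not rank one computations are the finite braid relations. For completeness we check these in general.

Given two reduced words for an element of $W$, let $F$ be the product of the $J_s^{-1}$ along the first, followed by the inverse of that product along the second. By \cite[\S3.1]{MR1}, which uses only rank one facts, the two products take $\str_{\spr}(\lambda)$ to the same object when $\lambda$ is dominant. So on $\tg$ the object $F\str(\lambda)$ restricts to a line bundle on $\spr$. It is then a line bundle, because $\gm$ is contracting.

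Let $\mathcal K$ be the kernel of $F$. Its support is projective over the second factor, and $p_{2*}(\mathcal K\otimes p_1^*\str(n\rho))$ is a line bundle for all $n\ge0$. By Serre vanishing, $\mathcal K$ is a sheaf with no nonzero subsheaf supported over $\tg\setminus\tg_\rs$. Over $\tg_\rs$ it is a line bundle on the diagonal. Hence the ideal of the diagonal kills $\mathcal K$, and $\mathcal K\cong\str_\Delta$ because $F\str\cong\str$. The corresponding kernel $\mathcal K'$ on $\spr$ satisfies $(1\times i)_*\mathcal K'\cong(i\times1)^*\mathcal K$, so it is $\str_\Delta$ too.
\end{remark}

\subsection{The Springer resolution}
For a reduced expression $w_\lambda=\omega s_1\cdots s_n$ with $\omega\in\Omega$, define objects of $\tD$ by
\[\tcos(\lambda)=J_{s_n}\cdots J_{s_1}J_\omega\str,\qquad \tstd(\lambda)=J_{s_n}^{-1}\cdots J_{s_1}^{-1}J_\omega\str.\]
Put $\nabla(\lambda)=i^*\tcos(\lambda)$ and $\Delta(\lambda)=i^*\tstd(\lambda)$. For dominant $\lambda$ we have $\nabla(\lambda)=\str(\lambda)$. The following holds in every characteristic.

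\begin{prop}[{\cite[\S3]{MR1}}]\label{prop:MR}
The heart $\E$ of the exotic t-structure on $\D$ is a graded highest weight category, with standard objects $\Delta(\lambda)\la n\ra$ and costandard objects $\nabla(\lambda)\la n\ra$. The realization functor $\der(\E)\to\D$ is an equivalence.
\end{prop}

Let $s$ be a simple reflection. If $\lambda\cdot s\ne\lambda$, then $w_{\lambda\cdot s}=w_\lambda s$. Put $\epsilon=1$ if $\lambda\cdot s>\lambda$, and $\epsilon=-1$ otherwise. Then
\begin{equation}\label{eq:J}
J_s^\epsilon\tcos(\lambda)\cong\tcos(\lambda\cdot s),\qquad J_s^{-\epsilon}\tstd(\lambda)\cong\tstd(\lambda\cdot s).
\end{equation}
If $\lambda\cdot s=\lambda$, then $w_\lambda s=tw_\lambda$ for a finite simple reflection $t$, so $J_s$ acts on both objects by $\la-1\ra$. By (B2), each object in the first column below is therefore an extension, in some order, of the two objects listed beside it:
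\begin{equation}\label{eq:rec}
\begin{array}{c|c|c}
&\lambda\cdot s\ne\lambda&\lambda\cdot s=\lambda\\ \hline
\Xi_s\tcos(\lambda)&\tcos(\lambda\cdot s),\ \tcos(\lambda)\la\epsilon\ra&\tcos(\lambda)\la1\ra,\ \tcos(\lambda)\la-1\ra\\
\Xi_s\tstd(\lambda)&\tstd(\lambda\cdot s),\ \tstd(\lambda)\la-\epsilon\ra&\tstd(\lambda)\la1\ra,\ \tstd(\lambda)\la-1\ra
\end{array}
\end{equation}

An \emph{expression} is a sequence $x=(\omega,s_1,\dots,s_n)$ with $\omega\in\Omega$ and each $s_k$ a simple reflection. Its \emph{Bott--Samelson objects} are
\[\tB_x=\Xi_{s_n}\cdots\Xi_{s_1}J_\omega\str,\qquad\sB_x=i^*\tB_x .\]
By \eqref{eq:rec}, $\sB_x$ is a tilting object of $\E$; see \cite{Do} and \cite[\S4]{MR1}. If $x$ is a reduced expression for $w_\lambda$, then $\sB_x$ is the sum of the indecomposable tilting object $\sT(\lambda)$ and of twists of objects $\sT(\nu)$ with $\nu<\lambda$.

It follows that for a lower set $\Gamma$, the standard and the costandard objects with weights in $\Gamma$ generate the same triangulated category. Hence the Bruhat order can serve as the highest weight order, in place of the refinement used in \cite{MR1}. We write $\E_\Gamma$ for the Serre subcategory generated by the $\sL(\nu)\la n\ra$ with $\nu\in\Gamma$.

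Finally, the triangulated category generated by the twists of the $\tstd(\lambda)$ is stable under all $J_\omega$ and $\Xi_s$, hence under the braid group. It thus contains all line bundles, and equals $\tD$. The same holds for the $\tcos(\lambda)$ and, by triangularity, for the $\tB_x$.

\section{Bott--Samelson vector bundles}\label{sec:vb}

\subsection{A splitting}
The next lemma is a coherent counterpart of the fact that the Soergel bimodule of $w_I$ is a summand of a Bott--Samelson bimodule.

\begin{lemma}\label{lem:split}
Let $w_I=s_1\cdots s_n$ be a reduced expression. For every $\cF\in\tD$, the object $\Xi_I\cF$ is a direct summand of $\Xi_{s_n}\cdots\Xi_{s_1}\cF$.
\end{lemma}

\begin{proof}
We may assume $n\geq1$. Put $F_I=\pi_I^*\pi_{I*}$ and $F'_I=\pi_I^!\pi_{I*}\cong F_I\la-2n\ra$, and define $F_s$ and $F_s'$ likewise. Let these functors act on $\tg\times\tg$ through the second factor. Applying one of them to a Fourier--Mukai kernel composes the transform with that functor. So it suffices to show that $F_I\str_\Delta$ is a summand of $F_{s_n}\cdots F_{s_1}\str_\Delta$.

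The functor $F_I$ is a comonad and $F_I'$ is a monad. For each simple $s\in W_I$ the map $\pi_I$ factors through $\pi_s$, which gives morphisms $F_I\to F_s$ and $F'_s\to F'_I$. We obtain
\[a:F_I\to (F_I)^n\to F_{s_n}\cdots F_{s_1},\qquad b:F'_{s_n}\cdots F'_{s_1}\to(F_I')^n\to F'_I .\]
After a twist by $\la2n\ra$, $b$ is a morphism $F_{s_n}\cdots F_{s_1}\to F_I$. We claim that $ba$ is invertible on $F_I\str_\Delta$.

The scheme $\mathrm{St}=\tg\times_{\tg_I}\tg$ parametrizes triples $(\xi,B_1,B_2)$, where $B_1,B_2$ are in relative position $w\in W_I$ and $\xi$ vanishes on the Lie algebras of both unipotent radicals. For fixed $w$ these triples form a vector bundle of rank $\dim B-\ell(w)$ over a variety of dimension $\dim G/B+\ell(w)$. So $\mathrm{St}$ has the expected dimension $\dim G$, and $F_I\str_\Delta\cong\str_{\mathrm{St}}$. The equations of $\mathrm{St}$ are linear in $\xi$. Its $\gm$-invariant functions are thus functions on $G/B\times_{G/P_I}G/B$, and are constant. Hence $ba$ is a scalar.

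To see that this scalar is nonzero, restrict to $\tg_\rs\times\tg_\rs$, where all our maps are torsors under finite groups. There $\str_{\mathrm{St}}$ is the sum of the structure sheaves of the disjoint graphs of the elements of $W_I$. The object $F_{s_n}\cdots F_{s_1}\str_\Delta$ is a sum of such sheaves, one for each of the $2^n$ subwords. The map $a$ sends the summand of $w$ diagonally to the summands of the subwords with product $w$. The map $b$ adds up these summands, up to the automorphisms of its source and target that come from identifying $\pi^!$ with $\pi^*$. Only the full word has product $w_I$. So $a$ and $b$ are both isomorphisms along the graph of $w_I$.
\end{proof}

Together with \eqref{eq:rec}, the lemma shows that
\begin{equation}\label{eq:filt}
i^*\Xi_I\tstd(\nu)\ \text{ has a standard filtration with weights in }W_I\nu ,
\end{equation}
and similarly for costandard objects. This object is nonzero. Indeed, $\tstd(\nu)$ is a line bundle on $\tg_\rs$, so $\Xi_I\tstd(\nu)\neq0$, and $i^*$ is conservative because $\gm$ is contracting.

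\subsection{Local freeness}
The next proof uses the alcove walk identity in the braid group (see \cite{Go}). It is in the spirit of the Wakimoto filtrations of \cite{AB}.

\begin{prop}\label{prop:vb}
Every Bott--Samelson object $\tB_x$ is a vector bundle.
\end{prop}

\begin{proof}
Let $\mathcal V$ be the class of $\cF\in\tD$ such that $J_v\cF$ is a vector bundle for every $v\in W$. It contains $\str$ by (B1). We show that it is stable under all $J_\omega$ and $\Xi_s$.

Let $v\in W$, and let $y$ be a simple reflection or an element of $\Omega$. For regular dominant $\nu$ we have $\ell(t_\nu v^{-1})=\ell(t_\nu)-\ell(v)$, so $T_{t_\nu v^{-1}}=\theta_\nu T_v^{-1}$. Write $t_\nu v^{-1}y^{-1}=t_{\nu'}u^{-1}$ with $u\in W$, and take $\nu$ so far from the walls that $\nu'$ is also regular dominant. We have $T_{t_\nu v^{-1}y^{-1}}=T_{t_\nu v^{-1}}T_y^{-\epsilon}$ for some sign $\epsilon$, with $\epsilon=1$ if $y\in\Omega$. Thus $\theta_{\nu'}T_u^{-1}=\theta_\nu T_v^{-1}T_y^{-\epsilon}$, that is, $T_y^\epsilon T_v=T_u\theta_{\nu-\nu'}$. Therefore
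\[J_vJ_y^\epsilon\cF\cong J_u\cF\otimes\str(\nu-\nu'),\]
which is a vector bundle for $\cF\in\mathcal V$. This settles the case $y\in\Omega$. If $y=s$, one of the two triangles of (B2) exhibits $J_v\Xi_s\cF$ as an extension of $J_vJ_s^\epsilon\cF$ and a twist of $J_v\cF$, in some order. So it is a vector bundle.
\end{proof}

\begin{cor}\label{cor:van}
For $\lambda\in\wts_I^+$, the complex $\mu_*\str(\lambda)$ is concentrated in degree $0$. In particular $\mu_*\str_{\spr}\cong\str_{\spr^I}$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:split}, $\Xi_I\tB_x$ is a summand of a Bott--Samelson object, so it is a vector bundle. Since $\pi_I$ is surjective, every derived fibre of $\pi_{I*}\tB_x$ lies in degree $0$. Hence $\pi_{I*}\tB_x$ is a vector bundle. The Koszul resolution of $i_*\sB_x$ by twists of $\tB_x$ then shows that $q_{I*}\mu_*\sB_x=\pi_{I*}i_*\sB_x$ lies in degrees $\le0$. As $q_I$ is finite, $\mu_*\sT(\nu)$ lies in degrees $\le0$ for every $\nu$.

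There is a surjection $\sT(\nu)\to\nabla(\nu)$ in $\E$ whose kernel has a costandard filtration with smaller weights. By induction, $\mu_*\nabla(\nu)$ lies in degrees $\le0$. For dominant $\nu$ we have $\nabla(\nu)=\str(\nu)$, which proves the claim for such weights. Any $\lambda\in\wts_I^+$ becomes dominant after adding a character of $P_I$, and the projection formula concludes.
\end{proof}

Taking $I=\Sigma$, for which $\spr^I$ is affine, we obtain Theorem \ref{thm:D}.

\section{Case of a partial resolution}\label{sec:partial}

\subsection{Perfect complexes}
By Corollary \ref{cor:van} and the projection formula, $\mu^*$ is fully faithful on perfect complexes. Its essential image is a thick subcategory $\Pf\subset\D$. Let $\Kr\subset\D$ be the kernel of $\mu_*$.

\begin{lemma}\label{lem:perf}
The thick subcategory $\Pf$ is generated by the objects $i^*\Xi_I\cF$ with $\cF\in\tD$. Moreover, $\Kr=\Pf^\perp={}^\perp\Pf$.
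\end{lemma}

\begin{proof}
The object $i^*\Xi_I\cF$ is a twist of $\mu^*q_I^*\pi_{I*}\cF$. It lies in $\Pf$ because $\tg_I$ is smooth.

For the converse, write $\spr^I=G\times^{P_I}\Spec A$, where $A$ is nonnegatively graded with $A_0=\Bbbk$. Every equivariant coherent sheaf is a quotient of a sum of twists of bundles associated with $P_I$-modules. Every equivariant vector bundle is filtered by such twists, according to the degree of its generators. Hence perfect complexes are generated by the $q_I^*\cG$, with $\cG$ an equivariant vector bundle on $\tg_I$. By the triangle identity, $\pi_I^*\cG$ is a summand of $\pi_I^*\pi_{I*}\pi_I^*\cG$. This proves the first claim.

For $\cG\in\D$ we have $\Hom(i^*\Xi_I\cF,\cG)\cong\Hom(\cF,\Xi_Ii_*\cG)$. The functor $i^!$ is $i^*$ up to shift and twist. So, up to shift and twist, we also have $\Hom(\cG,i^*\Xi_I\cF)\cong\Hom(\Xi_Ii_*\cG,\cF)$. Thus $\cG$ is orthogonal to $\Pf$, on either side, if and only if $\Xi_Ii_*\cG=0$. As $\pi_I$ is surjective and $q_I$ is finite, this means $\mu_*\cG=0$.
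\end{proof}

The first part of the next lemma extends \cite[Lemma 3.5]{CRS}.

\begin{lemma}\label{lem:maps}
\begin{enumerate}
\item If $s\in W_I$ is simple and $s\nu<\nu$, there are morphisms $\nabla(\nu)\to\nabla(s\nu)\la-1\ra$ and $\Delta(s\nu)\la1\ra\to\Delta(\nu)$ with cones in $\Kr$.
\item If $\cF\in\Pf\cap\E$ and $\nu\notin-\wts_I^+$, then $\uHom(\cF,\sL(\nu))=\uHom(\sL(\nu),\cF)=0$.
\item If $\cF\in\Pf$ has a standard filtration, the total number of twists of $\Delta(\nu)$ in it depends only on $W_I\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (B3) there is a morphism $J_s\to\la-1\ra$ whose cone, up to shift and twist, has kernel $\str_{Y_s}(-\rho,\rho-\alpha)$. The two projections $Y_s\to\spr$ agree after composition with $\pi_Ii$. The first is a $\mathbb P^1$-bundle over its image, and our line bundle has degree $-1$ on its fibres. By the projection formula, $\pi_{I*}i_*$ kills the cone, and hence so does $\mu_*$. Now apply this morphism to $\nabla(s\nu)$ and to $\Delta(\nu)$, and use \eqref{eq:J}.

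(2) Choose a simple $s\in W_I$ with $s\nu<\nu$. The map $\nabla(\nu)\to\nabla(s\nu)\la-1\ra$ kills the socle $\sL(\nu)$. By Lemma \ref{lem:perf} it induces an isomorphism on $\uHom(\cF,-)$. So $\uHom(\cF,\sL(\nu))=0$. The other vanishing is dual.

(3) This number is $\dim\uHom(\cF,\nabla(\nu))$, so the claim follows from (1) and Lemma \ref{lem:perf}.
\end{proof}

\subsection{Projective objects}
For a finite lower set $\Gamma$ and $\eta\in\Gamma$, let $\sQ_\Gamma(\eta)$ be the projective cover of $\sL(\eta)$ in $\E_\Gamma$. It has a standard filtration with $\Delta(\eta)$ on top and all other weights larger than $\eta$. It has no higher extensions, computed in $\D$, with objects of $\E_\Gamma$.

\begin{prop}\label{prop:proj}
\begin{enumerate}
\item If $\nu\notin-\wts_I^+$, then $\mu_*\sL(\nu)=0$.
\item If $\Gamma$ is saturated and $\eta\in\Gamma\cap-\wts_I^+$, then the projective cover and the injective hull of $\sL(\eta)$ in $\E_\Gamma$ lie in $\Pf$.
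\end{enumerate}
\end{prop}

Under the hypotheses of \cite{CRS}, part (1) is their Proposition 4.1.

\begin{proof}
We first lift $\sQ_\Gamma(\eta)$, together with its standard filtration, to an iterated extension $\tQ_\Gamma(\eta)$ of twists of objects $\tstd(\nu)$. Here $\Gamma$ is any finite lower set, and we use induction on $|\Gamma|$. Let $\nu\in\Gamma$ be maximal. If $\eta=\nu$, take $\tstd(\nu)$. Otherwise there is an exact sequence
\[0\to\cG\to\sQ_\Gamma(\eta)\to\sQ_{\Gamma\setminus\nu}(\eta)\to0,\]
where $\cG$ is a sum of twists of the projective object $\Delta(\nu)$. Thus $\uHom^j(\sQ_{\Gamma\setminus\nu}(\eta),\cG)=0$ for $j>1$, and the class of this extension lifts by Lemma \ref{lem:nak}(1).

Now let $\Gamma$ be saturated, and put $\cF_\eta=i^*\Xi_I\tQ_\Gamma(\eta)\in\Pf$ for $\eta\in\Gamma$. By \eqref{eq:filt}, $\cF_\eta$ lies in $\E_\Gamma$, and so does $i^*\Xi_I\tstd(\nu)$ for $\nu\in\Gamma$. Hence $\uHom^{>0}(\sQ_\Gamma(\eta),i^*\Xi_I\tstd(\nu))=0$. Lemma \ref{lem:nak}(1) and the self-adjointness of $\Xi_I$ give
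\[\uHom^{>0}(\Xi_I\tQ_\Gamma(\eta),\tstd(\nu))\cong\uHom^{>0}(\tQ_\Gamma(\eta),\Xi_I\tstd(\nu))=0 .\]
By the same lemma, $\uHom^{>0}(\cF_\eta,\Delta(\nu))=0$. Induction on $\nu$, using the surjection $\Delta(\nu)\to\sL(\nu)$, gives $\uHom^{>0}(\cF_\eta,\sL(\nu))=0$. So $\cF_\eta$ is projective in $\E_\Gamma$.

(1) Let $\nu\in\Gamma$ with $\nu\notin-\wts_I^+$. By projectivity and Lemma \ref{lem:maps}(2), $\uHom^j(\cF_\eta,\sL(\nu))=0$ for all $j$ and all $\eta\in\Gamma$. By triangularity, the twists of the $\tQ_\Gamma(\eta)$ generate a triangulated category containing $\tstd(\eta)$ for all $\eta\in\Gamma$. Since $\Gamma$ can be taken arbitrarily large, $\sL(\nu)$ is right orthogonal to $i^*\Xi_I\tD$. So it lies in $\Kr$ by Lemma \ref{lem:perf}.

(2) The object $\cF_\eta$ surjects onto the nonzero object $i^*\Xi_I\tstd(\eta)$. By \eqref{eq:filt} and Lemma \ref{lem:maps}(2), every simple quotient of the latter is a twist of $\sL(\eta)$. Hence a twist of $\sQ_\Gamma(\eta)$ is a summand of $\cF_\eta$, and $\sQ_\Gamma(\eta)\in\Pf$. For injective hulls, reverse the arrows and use the $\tcos(\nu)$. All the lemmas we used apply on both sides.
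\end{proof}

\subsection{The t-structure}
Let $\Se\subset\E$ be the Serre subcategory generated by the $\sL(\nu)\la n\ra$ with $\nu\notin-\wts_I^+$. Let $\D_\Se\subset\D$ consist of the objects with exotic cohomology in $\Se$. By Proposition \ref{prop:MR} and \cite[Theorem 3.2]{Mi}, we have $\D/\D_\Se\cong\der(\E/\Se)$. By Proposition \ref{prop:proj}(1), $\D_\Se\subset\Kr$.

\begin{thm}\label{thm:quot}
The functor $\mu_*$ induces an equivalence $\der(\E/\Se)\cong\D/\D_\Se\xrightarrow{\sim}\D^I$. In particular $\Kr=\D_\Se$.
\end{thm}

\begin{proof}
For full faithfulness, fix a saturated $\Gamma$ and $\cG\in\E_\Gamma$. It suffices to prove that
\[c^j_\cF:\Hom_{\D/\D_\Se}(\cF,\cG[j])\to\Hom_{\D^I}(\mu_*\cF,\mu_*\cG[j])\]
is bijective for all $j$ and all $\cF\in\E_\Gamma$. If $\cF\in\Pf$, both sides equal $\Hom_\D(\cF,\cG[j])$. For the left side this holds because $\Pf\subset{}^\perp\D_\Se$, and for the right side because $\mu^*\mu_*\cF\cong\cF$.

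Up to twist, $\E_\Gamma$ has finitely many simple objects. So the cohomology sheaves of the objects $\mu_*\cF$, $\cF\in\E_\Gamma$, lie in a fixed finite range of degrees. Hence there is a $j_0$, independent of $\cF$, such that both sides vanish for $j\le j_0$.

Each $\cF\in\E_\Gamma$ receives a map $\sQ\to\cF$ with cokernel in $\Se$, where $\sQ$ is a finite sum of twists of objects $\sQ_\Gamma(\eta)$ with $\eta\in-\wts_I^+$. By Proposition \ref{prop:proj}(2), $\sQ\in\Pf$. The kernel $\cF'$ lies in $\E_\Gamma$, and $\cF'\to\sQ\to\cF\to$ is a distinguished triangle in $\D/\D_\Se$. Suppose that $c^{j-1}$ is bijective on all of $\E_\Gamma$. The four lemma shows that $c_\cF^j$ is injective for every $\cF\in\E_\Gamma$. In particular $c^j_{\cF'}$ is injective, and the other four lemma shows that $c^j_\cF$ is surjective. Full faithfulness follows by induction on $j$.

The category $\der(\E/\Se)$ is idempotent complete \cite{BS}, so its image is thick. We finish with a well-known truncation argument. For $\cF\in\D^I$, the complex $\mu^*\cF$ is bounded above, and $\mu_*\mu^*\cF\cong\cF$. Truncation in the ordinary t-structure gives a triangle
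\[\mu_*\tau^{<-n}\mu^*\cF\to\cF\to\mu_*\tau^{\ge-n}\mu^*\cF\to .\]
Since $\mu_*$ has finite cohomological dimension, the first map vanishes for large $n$. Then $\cF$ is a summand of an object of the image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Transport the natural t-structure of $\der(\E/\Se)$ to $\D^I$. Its heart is $\E^I=\E/\Se$, and $\mu_*$ is t-exact. The two halves of any other t-structure making $\mu_*$ t-exact contain the two halves of this one, so the t-structures coincide. The remaining assertions are Theorem \ref{thm:quot}.
\end{proof}

By uniqueness, this is the t-structure of \cite{CRS} when that is defined. Theorem \ref{thm:quot} and Lemma \ref{lem:perf} also give
\begin{equation}\label{eq:hom}
\uHom^j(\cF,\cG)\cong\uHom^j(\mu_*\cF,\mu_*\cG)\qquad\text{if $\cF\in\Pf$ or $\cG\in\Pf$.}
\end{equation}

\section{Study of the heart}\label{sec:heart}

\subsection{The properly stratified structure}
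We use the definition of \cite[\S2]{ARd1} and \cite[Definition 4.2]{CRS}.

\begin{defn}\label{def:ps}
Let $\mathcal A$ be a graded abelian category of finite length. Suppose that its simple objects $L_\gamma$, up to twist, are indexed by a poset in which each set $\{\xi\le\gamma\}$ is finite. Then $\mathcal A$ is \emph{graded properly stratified} if $\mathrm{End}(L_\gamma)=\Bbbk$ for all $\gamma$, and there are objects $\bar\Delta_\gamma,\Delta_\gamma,\bar\nabla_\gamma,\nabla_\gamma$ satisfying the following conditions and their duals.
\begin{enumerate}
\item There is a surjection $\bar\Delta_\gamma\to L_\gamma$ with kernel in $\mathcal A_{<\gamma}$. If $\xi\not\ge\gamma$, then $\uHom(\bar\Delta_\gamma,L_\xi)=\uExt^1(\bar\Delta_\gamma,L_\xi)=0$.
\item $\Delta_\gamma$ is a projective cover of $L_\gamma$ in $\mathcal A_{\le\gamma}$, and is filtered by twists of $\bar\Delta_\gamma$.
\item $\uExt^2(\Delta_\gamma,\bar\nabla_\xi)=0$ for all $\xi$.
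\end{enumerate}
\end{defn}

Let $\lambda\in\wts_I^+$, and let $\Gamma$ be a saturated set in which $\lambda$ is maximal. Let $\sM(\lambda)$ and $\sN(\lambda)$ be the projective cover and the injective hull of $\sL(\lambda^-)$ in $\E_\Gamma$. If $\nu\in\Gamma$ and $\nu\geq\lambda^-$, then $\dm_I(\nu)\geq\lambda$, so $\nu\in W_I\lambda$. Hence $\sM(\lambda)$ has a standard filtration, and $\sN(\lambda)$ a costandard filtration, with weights in $W_I\lambda$. In particular they do not depend on $\Gamma$. Both lie in $\Pf$ by Proposition \ref{prop:proj}.

Put $d=\ell(w_\lambda)-\ell(w_{\lambda^-})$, and define $\sL_I(\lambda)=\mu_*\sL(\lambda^-)\la-d\ra$ and
\begin{align*}
\bar\Delta_I(\lambda)&=\mu_*\Delta(\lambda^-)\la-d\ra,&\Delta_I(\lambda)&=\mu_*\sM(\lambda)\la-d\ra,\\
\bar\nabla_I(\lambda)&=\mu_*\nabla(\lambda^-)\la-d\ra,&\nabla_I(\lambda)&=\mu_*\sN(\lambda)\la-d\ra.
\end{align*}
By Lemma \ref{lem:maps}(1), for $\nu\in W_I\lambda$ the objects $\mu_*\Delta(\nu)$ and $\mu_*\nabla(\nu)$ are twists of $\bar\Delta_I(\lambda)$ and $\bar\nabla_I(\lambda)$. Also $\bar\nabla_I(\lambda)\cong\mu_*\nabla(\lambda)$, so our normalization is that of \cite{CRS}.

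\begin{thm}\label{thm:ps}
With these objects, $\E^I$ is graded properly stratified with respect to $(\wts_I^+,\le)$. The same holds for any refinement of $\le$ in which each element has finitely many predecessors.
\end{thm}

\begin{proof}
The simple objects of the Serre quotient $\E^I$ are the twists of the $\sL_I(\lambda)$, and their endomorphisms are scalars. By Theorem \ref{thm:quot}, Ext groups in $\E^I$ can be computed in $\D^I$. We check (1)--(3). The dual conditions are proved in the same way, since \eqref{eq:hom} holds on both sides.

The set of predecessors of $\lambda$, for $\le$ or for a refinement, has the form $\Gamma\cap\wts_I^+$ with $\Gamma$ saturated and $\lambda$ maximal in $\Gamma$. For $\xi$ in this set, \eqref{eq:hom} identifies $\uExt^j(\Delta_I(\lambda),\sL_I(\xi))$ with a twist of $\uExt^j(\sM(\lambda),\sL(\xi^-))$. So $\Delta_I(\lambda)$ is the required projective cover. The standard filtration of $\sM(\lambda)$ gives a filtration of $\Delta_I(\lambda)$ by twists of $\bar\Delta_I(\lambda)$. This proves (2). Similarly, $\uExt^j(\Delta_I(\lambda),\bar\nabla_I(\xi))$ is a twist of $\uExt^j(\sM(\lambda),\nabla(\xi))$, which vanishes for $j>0$. This proves (3).

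The kernel of $\Delta(\lambda^-)\to\sL(\lambda^-)$ has composition factors of weights $\nu<\lambda^-$, and these satisfy $\dm_I(\nu)<\lambda$. This gives the surjection in (1). Now let $\xi\not\geq\lambda$. Then $\sL(\xi^-)$ lies in the triangulated category generated by the twists of the $\nabla(\nu)$ with $\nu\le\xi$, and no such $\nu$ lies in $W_I\lambda$. So $\uExt^j(\Delta_I(\lambda),\sL_I(\xi))=0$ for all $j$. Suppose that $\uExt^j(\bar\Delta_I(\lambda),\sL_I(\xi))\ne0$, with $j$ minimal. By the filtration in (2), a twist of this group injects into $\uExt^j(\Delta_I(\lambda),\sL_I(\xi))$, a contradiction.
\end{proof}

\subsection{Tilting objects}
An object is \emph{tilting} if it has a standard and a proper costandard filtration, and \emph{cotilting} if it has a costandard and a proper standard filtration. We use two general facts about properly stratified categories, together with their duals \cite{AHLU}, \cite[\S2]{ARd1}. An object $X$ has a standard filtration if and only if $\uExt^1(X,\bar\nabla_\gamma)=0$ for all $\gamma$. Up to twist, the indecomposable tilting objects are classified by their highest weights.

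\begin{prop}\label{prop:tilt}
\begin{enumerate}
\item $\sT(\lambda)\in\Pf$ if and only if $\lambda\in\wts_I^+$.
\item The twists of the $\mu_*\sT(\lambda)$, $\lambda\in\wts_I^+$, are the indecomposable tilting objects of $\E^I$, and also its indecomposable cotilting objects. They are vector bundles.
\item $\mu^*$ induces equivalences $\tilt(\spr^I)\cong\tilt(\spr)\cap\Pf$ and $\der_{\mathrm{perf}}\coh(\spr^I)\cong\Pf\cong\Kb(\tilt(\spr)\cap\Pf)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $\sT(\lambda)\in\Pf$, then Lemma \ref{lem:maps}(3) shows that the weight $\dm_I(\lambda)$ occurs in it. So $\lambda=\dm_I(\lambda)$.

Conversely, let $\lambda\in\wts_I^+$, and let $x$ be a reduced expression for $w_\lambda$. The object $i^*\Xi_I\tB_x$ lies in $\Pf$, and is tilting by Lemma \ref{lem:split}. It is filtered by twists of the nonzero objects $i^*\Xi_I\tstd(\nu)$ with $\nu\le\lambda$, and $\nu=\lambda$ occurs. By \eqref{eq:filt}, all its weights are $\le\lambda$, and some weight in $W_I\lambda$ occurs. By Lemma \ref{lem:maps}(3), $\lambda$ itself occurs. Hence a twist of $\sT(\lambda)$ is a summand.

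(2) The object $\mu_*\sT(\lambda)$ has a proper standard and a proper costandard filtration, with highest weight $\lambda$. By \eqref{eq:hom} it is indecomposable, and
\[\uExt^1(\mu_*\sT(\lambda),\bar\nabla_I(\xi))=\uExt^1(\bar\Delta_I(\xi),\mu_*\sT(\lambda))=0\]
for all $\xi$. So it is tilting and cotilting, and the classification shows that there are no others. It is a perfect complex whose pullback under the surjection $\mu$ is a vector bundle, by Proposition \ref{prop:vb}. Hence it is a vector bundle.

(3) The first equivalence follows from (1) and (2). As for any highest weight category, $\Kb\tilt(\spr)\cong\der(\E)\cong\D$. The subcategory $\Kb(\tilt(\spr)\cap\Pf)$ is thick \cite{BS} and contained in $\Pf$. It contains every $i^*\Xi_I\tB_x$, and the $\tB_x$ generate $\tD$. So it equals $\Pf$ by Lemma \ref{lem:perf}.
\end{proof}

Theorem \ref{thm:B} follows from Theorem \ref{thm:ps} and Proposition \ref{prop:tilt}(2).

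\section{Parity sheaves}\label{sec:parity}

\subsection{A category of modules}
Let $K$ be the fraction field of $R$. An object of the category $\cC$ is a graded free $R$-module $M$ of finite rank with a decomposition $K\otimes_RM=\bigoplus_{\lambda\in\wts}M_\lambda$ into $K$-subspaces. Morphisms are graded $R$-linear maps that preserve the decompositions. Let $R_\lambda$ be the module $R$ with everything in label $\lambda$.

Let $w\in\Waff$ have image $v$ in $W$. We define $M^w$ to be the graded vector space $M$, with $f\in R$ acting as $v(f)$, and with $(M^w)_{\lambda\cdot w}=M_\lambda$. This is a right action of $\Waff$ on $\cC$.

Let $r\in\Waff$ be conjugate to a simple reflection. Its image in $W$ is some $s_\alpha$, and we put $a=\alpha^\vee\in R$. Define
\[\mathsf B_r(M)=\{(m,m')\in M\oplus M^r\mid m-m'\in aM\}\la-1\ra .\]
This is an $R$-module because $s_\alpha$ acts trivially on $R/aR$. It is free, being an extension of twists of $M$ and $M^r$, and it inherits a decomposition from $M\oplus M^r$. The definition gives
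\begin{equation}\label{eq:conj}
\mathsf B_r(M^w)^{w^{-1}}=\mathsf B_{wrw^{-1}}(M).
\end{equation}
There is a second description. The ring $A_r=\{(f,g)\in R\times R\mid f-g\in aR\}$ is an $R$-algebra through $f\mapsto(f,s_\alpha f)$, with basis $(1,1),(a,0)$. Hence
\begin{equation}\label{eq:tensor}
\mathsf B_r(M)\cong A_r\otimes_RM\la-1\ra ,
\end{equation}
where $R$ acts on the right-hand side through the diagonal of $A_r$.

\begin{lemma}\label{lem:adj}
There is a graded isomorphism $\uHom_\cC(\mathsf B_rM,N)\cong\uHom_\cC(M,\mathsf B_rN)$.
\end{lemma}

\begin{proof}
Over $K$, a morphism $\mathsf B_rM\to N$ is a pair of label-preserving maps $\phi_1:M\to N$ and $\phi_2:M^r\to N$. The module $\mathsf B_rM$ is spanned by the elements $(m,m)$ and $(am,0)$. So the pair is defined over $R$ exactly when $(\phi_1+\phi_2)(M)\subset N$ and $a\phi_1(M)\subset N$.

Likewise, a morphism $M\to\mathsf B_rN$ is a pair $\psi_1:M\to N$ and $\psi_2:M\to N^r$ over $K$ such that $(\psi_1-\psi_2)(M)\subset aN$ and $\psi_1(M)\subset N$. Maps $M^r\to N$ are the same as maps $M\to N^r$. The isomorphism is $(\psi_1,\psi_2)=(a\phi_1,-a\phi_2)$.
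\end{proof}

For an expression $x=(\omega,s_1,\dots,s_n)$, put $M_x=\mathsf B_{s_n}\cdots\mathsf B_{s_1}(R_{0\cdot\omega})$.

\subsection{The constructible side}
We take $\sI$ to be attached to the negative Borel subgroup of $G^\vee$. Then $t_\lambda\mapsto z^\lambda$ identifies $\Waff$ with the Iwahori--Weyl group. Let $L_\lambda\in\gr$ be the point $z^{-\lambda}$, and let $i_\lambda:\gr_\lambda\to\gr$ be the inclusion of its $\sI$-orbit. This orbit is an affine space of dimension $\ell(w_\lambda)$, and the closure order is $\le$. A lift of $w\in\Waff$ carries $L_\lambda$ to $L_{\lambda\cdot w^{-1}}$. We have $H^\bullet_\sI(\mathrm{pt},\Bbbk)=R$.

We recall some standard facts, valid over any field; see \cite{JMW} and \cite[\S\S2--3]{MR2}. For a simple reflection $s$, let $\sP_s$ be the minimal parahoric subgroup, and let $\cE_s=\underline\Bbbk_{\sP_s/\sI}[1]$. The functor $\cE_s\star(-)$ is self-adjoint, and it preserves $\sI$-equivariant parity complexes. For an expression $x$, put
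\[\cE_x=\cE_{s_n}\star\cdots\star\cE_{s_1}\star\delta_{0\cdot\omega},\]
where $\delta_{0\cdot\omega}$ is the skyscraper sheaf on the point $\gr_{0\cdot\omega}$. If $x$ is a reduced expression for $w_\lambda$, then $\cE_x$ is the sum of the parity sheaf $\cE(\lambda)$ and of shifts of objects $\cE(\nu)$ with $\nu<\lambda$.

For equivariant parity complexes, $\Hom^\bullet_\sI(\cE,\cE')$ is free over $R$, and $\Bbbk\otimes_R\Hom_\sI^\bullet(\cE,\cE')$ is the non-equivariant $\Hom^\bullet$. The functor $\cE_s\star(-)$ acts on the objects $i_{\lambda*}\underline\Bbbk[\dim\gr_\lambda]$ by the first row of \eqref{eq:rec}, with $[-1]$ in place of $\la1\ra$. Hence, by induction on the length of $x$,
\begin{equation}\label{eq:mult}
\dim H^{m-\dim\gr_\lambda}(\gr_\lambda,i_\lambda^!\cE_x)=(\sB_x:\nabla(\lambda)\la m\ra).
\end{equation}

For an equivariant complex $\cE$, put $\HH(\cE)=H^\bullet_\sI(\gr,\cE)$. The tangent weights of $\gr_\lambda$ at $L_\lambda$ are coroots of $G$, so its Euler class is nonzero in $R$. It follows that restriction to the fixed points gives an isomorphism
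\[K\otimes_R\HH(\cE)\cong\bigoplus_\lambda K\otimes_RH^\bullet_{T^\vee}(L_\lambda,\cE),\]
as one checks on the generators $i_{\lambda!}\underline\Bbbk$. For parity complexes $\HH(\cE)$ is free over $R$, so it is an object of $\cC$.

\begin{lemma}\label{lem:top}
Let $\cE$ and $\cE'$ be equivariant parity complexes.
\begin{enumerate}
\item $\HH(\cE_s\star\cE)\cong\mathsf B_s\HH(\cE)$. Hence $\HH(\cE_x)\cong M_x$.
\item The map $\Hom^\bullet_\sI(\cE,\cE')\to\uHom_\cC(\HH(\cE),\HH(\cE'))$ is injective. It is bijective if $\cE=\delta_{0\cdot\omega}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The convolution is pushed forward from $\sP_s\times^\sI\gr$, which fibres over $\sP_s/\sI\cong\mathbb P^1$. As $M=\HH(\cE)$ is free, the Leray--Hirsch theorem identifies its cohomology with $H^\bullet_{T^\vee}(\mathbb P^1)\otimes_RM\la-1\ra$. Restriction to the two fixed points identifies $H^\bullet_{T^\vee}(\mathbb P^1)$ with $A_s$, and the characteristic map with $f\mapsto(f,s_\alpha f)$. The fibres over these points map to $\gr$ by the identity and by a lift of $s$, so they contribute $M$ and $M^s$. Now use \eqref{eq:tensor}.

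(2) For arbitrary equivariant complexes, consider the natural map
\[K\otimes_R\Hom^\bullet_\sI(\cE,\cE')\to\bigoplus_\lambda\Hom_K(\HH(\cE)_\lambda,\HH(\cE')_\lambda).\]
Take first $\cE=i_{\lambda!}\underline\Bbbk$ and $\cE'=i_{\nu*}\underline\Bbbk$. If $\lambda\neq\nu$, both sides vanish. If $\lambda=\nu$, both are one-dimensional, and the canonical morphism acts by the Euler class. So the map is bijective for these objects, and hence in general. For parity complexes $\Hom^\bullet_\sI$ is torsion-free, which gives injectivity.

Let $\lambda=0\cdot\omega$. By parity there is an exact sequence
\[0\to\Hom^\bullet_\sI(\delta_\lambda,\cE')\to\HH(\cE')\to H^\bullet_\sI(\gr\setminus\gr_\lambda,\cE')\to0\]
whose last term is free over $R$. Over $K$, the first term is $\HH(\cE')_\lambda$. So the first term is $\HH(\cE')\cap\HH(\cE')_\lambda=\uHom_\cC(R_\lambda,\HH(\cE'))$.
\end{proof}

\subsection{The coherent side}
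Let $e\in(\fg/\fu)^*$ be equal to $1$ on the simple root vectors, and to $0$ on $\ft$ and on all other root vectors. Consider the section
\[\sigma:\ft^*\to\tg,\qquad h\mapsto(e+h,B).\]
It is equivariant for $\gm$, embedded in $G\times\gm$ by $z\mapsto((2\rho^\vee)(z)^{-1},z)$. So $\sigma^*\cF$ is a complex of graded $R$-modules. Let $\tD^{\mathrm{fr}}\subset\tD$ consist of the $\cF$ for which it is a free module in degree $0$.

Let $h\in\ft^*(K)$ be the generic point. By \S\ref{ss:parabolic}, we have $e+h=u\cdot h$ for a unique $u\in U(K)$. The stabilizer of $e+h$ in $B_K$ is the torus $uT_Ku^{-1}$, which we identify with $T_K$ through $B/U$. Its weight spaces decompose $K\otimes_R\sigma^*\cF$. This defines an $R$-linear functor $\kappa:\tD^{\mathrm{fr}}\to\cC$.

\begin{lemma}\label{lem:coh}
\begin{enumerate}
\item For every simple reflection $s$, the functor $\Xi_s$ preserves $\tD^{\mathrm{fr}}$, and $\kappa(\Xi_s\cF)\cong\mathsf B_s\kappa(\cF)$. Moreover $\kappa(\tB_x)\cong M_x$.
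\item The map $\uHom(\tB_x,\tB_y)\to\uHom_\cC(M_x,M_y)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) First let $s=s_\alpha$ be finite, and put $a=\alpha^\vee$. The base change $Z$ of $\pi_s$ along $\pi_s\sigma$ consists of the pairs $(h,gB)\in\ft^*\times P_s/B$ with $(e+h)(g\cdot e_{-\alpha})=0$. The point $\dot sB$ never satisfies this condition. On its complement write $g=u_\alpha(c)$. Since $u_\alpha(c)\cdot e_{-\alpha}=e_{-\alpha}+c\alpha^\vee-c^2e_\alpha$, we find
\[Z=\Spec R[c]/(c(c-a)).\]
Thus the Cartier divisor $\tg\subset\tg_s\times_{G/P_s}G/B$ pulls back to a Cartier divisor. So the base change is Tor-independent, and $\sigma^*\pi_s^*\pi_{s*}\cF\cong R\Gamma(Z,\cF|_Z)$.

On $Z$ we have
\[u_\alpha(-c)\cdot(e+h)=e+(h-c\alpha).\]
Indeed, the two sides agree on $\ft$, and both vanish on $\fu$. They agree on positive root vectors because $\beta+k\alpha$ is never a simple root for $\beta>0$ and $k\geq1$. So the map $Z\to\tg$ is the translate by $u_\alpha(c)$ of $\sigma q$, where $q(h,c)=h-c\alpha$. By equivariance, $\cF|_Z\cong q^*\sigma^*\cF$. This isomorphism is graded, with $c$ in degree $2$. Restriction to the sections $c=0$ and $c=a$ identifies $\Bbbk[Z]$ with $A_s$, and $q^*$ with $f\mapsto(f,sf)$. Therefore
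\begin{equation}\label{eq:sigma}
\sigma^*\Xi_s\cF\cong A_s\otimes_R\sigma^*\cF\la-1\ra ,
\end{equation}
and the counit is restriction to $c=0$.

We check the labels over $K$. The section $c=0$ contributes $\kappa(\cF)$. The torus $uTu^{-1}$ fixes both points of the fibre, and its fixed points on $P_s/B$ are $B$ and $u\dot sB$. So $u_\alpha(a)^{-1}u\in B\dot s^{-1}$. Conjugation by $u_\alpha(a)^{-1}$ thus carries this torus to the stabilizer of $e+sh$, and induces $s$ on $T$. Hence the section $c=a$ contributes $\kappa(\cF)^s$. With \eqref{eq:tensor}, this proves the first claim for finite $s$.

By (B2) and \eqref{eq:sigma}, $\sigma^*J_s^{-1}\cF$ is $(0,aR)\otimes_R\sigma^*\cF\la-1\ra$. So $J_s^{-1}\cF\in\tD^{\mathrm{fr}}$ if and only if $\cF\in\tD^{\mathrm{fr}}$, and then $\kappa(J_s^{\pm1}\cF)\cong\kappa(\cF)^s\la\mp1\ra$. We also have $\kappa(\cF\otimes\str(\lambda))\cong\kappa(\cF)^{t_\lambda}\la-\la\lambda,2\rho^\vee\ra\ra$. Hence, for a braid $b$ with image $w\in\Waff$, the functor $J_b$ preserves $\tD^{\mathrm{fr}}$, and there is an integer $n$ such that
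\[\kappa(J_b^{\pm1}\cF)\cong\kappa(\cF)^{w^{\pm1}}\la\pm n\ra\qquad\text{for all }\cF\in\tD^{\mathrm{fr}}.\]
The first claim for non-finite $s$ now follows from (B4) and \eqref{eq:conj}. For $b=T_\omega$ we have $n=0$, because $T_\omega$ has finite order. So $\kappa(J_\omega\str)\cong R_{0\cdot\omega}$, and $\kappa(\tB_x)\cong M_x$.

(2) By Lemma \ref{lem:nak}(2), the left side is free over $R$. It is a space of $B$-equivariant morphisms on $(\fg/\fu)^*$. The generic fibre of $(\fg/\fu)^*\to\ft^*$ is the orbit $B_K/T_K$. By flat base change, $K\otimes_R\uHom(\tB_x,\tB_y)$ is therefore the space of label-preserving maps $K\otimes_RM_x\to K\otimes_RM_y$.
\end{proof}

\subsection{The equivalence}

\begin{thm}\label{thm:ABG}
In every characteristic there is an equivalence $\parity_{(\sI)}(\gr,\Bbbk)\cong\tilt(\spr)$ taking $[1]$ to $\la-1\ra$ and $\cE(\lambda)$ to $\sT(\lambda)$.
\end{thm}

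\begin{proof}
For each expression $x$, fix isomorphisms $\HH(\cE_x)\cong M_x\cong\kappa(\tB_x)$. Lemmas \ref{lem:top} and \ref{lem:coh} give graded $R$-linear injections, compatible with composition,
\begin{equation}\label{eq:inj}
\Hom^\bullet_\sI(\cE_x,\cE_y)\hookrightarrow\uHom_\cC(M_x,M_y)\hookleftarrow\uHom(\tB_x,\tB_y).
\end{equation}
We claim that the three spaces have the same finite dimension in each degree. The functors $\cE_s\star(-)$, $\mathsf B_s$ and $\Xi_s$ are self-adjoint; for $\mathsf B_s$ this is Lemma \ref{lem:adj}. So we can move the reflections of $x$ to $y$, and assume that $x=(\omega)$.

Put $\lambda=0\cdot\omega$. The first injection is now bijective, by Lemma \ref{lem:top}(2). The two outer spaces are free over $R$. The left one has $\dim H^m(i_\lambda^!\cE_y)$ generators in degree $m$. By Lemma \ref{lem:nak}, the right one has $(\sB_y:\nabla(\lambda)\la m\ra)$ generators in degree $m$. These numbers agree by \eqref{eq:mult}, which proves the claim.

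So both maps in \eqref{eq:inj} are isomorphisms for all $x$ and $y$. Apply $\Bbbk\otimes_R(-)$. On the left we obtain non-equivariant morphisms. On the right we obtain $\uHom(\sB_x,\sB_y)$, by Lemma \ref{lem:nak}. Thus the full subcategories formed by the $\cE_x[n]$ and by the $\sB_x\la-n\ra$ are equivalent. Passing to direct sums and summands gives the desired equivalence.

Finally, let $x$ be a reduced expression for $w_\lambda$. Then $\cE(\lambda)$ is the only indecomposable summand of $\cE_x$ that is not a shift of some $\cE(\nu)$ with $\nu<\lambda$. The object $\sT(\lambda)$ is characterized in the same way. By induction, $\cE(\lambda)$ corresponds to $\sT(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $P=P_I$. The $\sP$-orbits are the unions $\bigcup_{\nu\in W_I\lambda}\gr_\nu$ for $\lambda\in\wts_I^+$, and $\gr_\lambda$ is open in such a union. Each $\sP$-orbit is simply connected and supports a parity sheaf \cite[\S4.1]{JMW}. This parity sheaf is an indecomposable parity complex for the $\sI$-orbits too, so it is $\cE(\lambda)$. Hence $\parity_{(\sP)}(\gr,\Bbbk)$ is the full subcategory of $\parity_{(\sI)}(\gr,\Bbbk)$ formed by the sums of shifts of the $\cE(\lambda)$ with $\lambda\in\wts_I^+$.

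By Theorem \ref{thm:ABG} and Proposition \ref{prop:tilt}, this subcategory corresponds to $\tilt(\spr)\cap\Pf\cong\tilt(\spr^I)$. This is the first equivalence. Taking bounded homotopy categories, we get an equivalence $\dmix_{(\sI)}(\gr,\Bbbk)\cong\D$ that carries $\dmix_{(\sP)}(\gr,\Bbbk)$ onto $\Pf$. The second equivalence follows from Proposition \ref{prop:tilt}(3). The third holds because $\D^I\cong\D/\Pf^\perp$, by Lemma \ref{lem:perf} and Theorem \ref{thm:quot}.
\end{proof}

\end{document}
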